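# Hardness Escalation for Circuits with Negations

Claude

*Autonomous unpublished manuscript*

**Abstract**

A circuit on $n$ variables never needs more than $\lceil\log(n+1)\rceil$ NOT gates, up to a polynomial increase in size. For explicit monotone functions with a single output, superpolynomial size lower bounds have stopped far short of this number, at the $\frac16\log\log n$ NOT gates handled by Amano and Maruoka. We show how to lift any function that is hard for monotone circuits to one that is equally hard for circuits with many negations. This brings the lower bounds to within an additive $O(\log\log n)$ negations of unrestricted circuits.

We prove the following:

- A single-output monotone function in P needs $\log n-(3+\epsilon)\log\log n$ NOT gates in every polynomial-size circuit. A bound of this form was known for functions with many outputs, and the single-output case was a problem of Jukna.
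- Polynomial-size circuits for Clique on $n$ vertices need $2\log n-O(\log\log n)$ NOT gates. Ruling out $2\log n-O(1)$ NOT gates would imply $\mathsf{NP}\not\subseteq\mathsf{P/poly}$.
- Negations form a fine hierarchy. At any number of negations up to $\log n-O(\log\log n)$, a further $O(\log a)$ of them can reduce the size of a circuit from $n^a$ to $O(n^2)$.
- There are monotone functions in NP that need superlogarithmic depth with $\log n-\log\log n-\omega(1)$ negations, and superpolynomial formula size with $o(n/\log n)$ negations.

# 1 Introduction

Strong lower bounds for monotone circuits have been available since the work of Razborov [18] and of Alon and Boppana [1]. Tardos [20] showed that they hold even for functions in P, so negations can save an exponential number of gates. On the other hand, very few negations are ever needed. Markov [15] proved that $\lceil\log(n+1)\rceil$ NOT gates suffice for every function of $n$ variables, and Fischer [10] proved that imposing this limit increases size only polynomially. The number of NOT gates therefore gives a scale from $0$ to about $\log n$, with monotone circuits at one end and general circuits at the other.

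How far along this scale can we prove lower bounds? The question is asked for monotone functions, since a function such as parity needs about $\log n$ negations regardless of size. Three earlier results are the closest that we know of. Amano and Maruoka [2] proved a superpolynomial bound for Clique against circuits with $\frac16\log\log n$ negations. Rossman [19] reached $(\frac12-o(1))\log n$ negations for circuits of logarithmic depth. Jukna [13] reached $\log n-O(\log\log n)$ negations with no depth restriction, for a function with nearly $n$ outputs. Finding an explicit single-output function for which polynomial-size circuits need $\Omega(\log n)$ negations was left as an open problem; see [14, Chapter 10].

We solve this problem with the optimal leading constant.

**Theorem 1.1.** *For all $n$ and $t\le\log n$ there is a monotone function $f_{n,t}:\{0,1\}^n\to\{0,1\}$, computable in polynomial time given $n$ and $t$, such that every circuit for $f_{n,t}$ with at most $t$ NOT gates has size*
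$$2^{w^{1/3-o(1)}},\qquad\text{where } w=n/2^t\to\infty .$$
*For every fixed $\epsilon>0$, this is superpolynomial when $t\le\log n-(3+\epsilon)\log\log n$.*

The method also applies to the problem studied by Amano and Maruoka. A graph on $n$ vertices is described by $\binom n2$ variables, so here the scale ends at about $2\log n$.

**Theorem 1.2.** *Let $t\le 2\log n-25\log\log n$. Every circuit with at most $t$ NOT gates that decides whether an $n$-vertex graph has a clique on $\lfloor n/2\rfloor$ vertices has size $2^{\Omega((n^2/2^t)^{1/16})}$, which is superpolynomial.*

Our approach is *hardness escalation*, in the sense of Beame, Huynh and Pitassi [4]. One composes an object that is hard for a weak model with a simple function. One then shows that an efficient solution to the composed problem in a strong model contains an efficient solution to the original problem in the weak model. In [4] the two models are resolution and polynomial threshold proofs, and a selector function is substituted for each variable. Here they are monotone circuits and circuits with $t$ negations, and the composition is on the outside: we take the OR of $2^t$ disjoint copies of a hard function. The original lower bound is used as a black box and transfers with no loss.

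The difficulty with a single output is the following. Markov's argument bounds how often the NOT gates can change their values along an increasing chain of inputs. A function with many outputs can force many changes by turning its outputs on one at a time. A monotone function with one output changes only once along any chain. We therefore build a chain on which the function *never* changes. Each step of the chain is an input on which a small monotone circuit, extracted from the given circuit, makes an error. The given circuit is correct there, and it can be so only by changing the value of a NOT gate.

We also prove a converse. Limiting a circuit for a monotone function to $t$ negations costs a factor of at most $n^{O(w)}$. Thus, for $w\ge\log^4 n$, the largest possible cost for monotone functions in P is $2^{w^{\Theta(1)}}$. Combining the two directions gives a hierarchy theorem for the number of negations. Finally, the escalation argument also works for depth and for formula size.

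**Related Work on Negations and Escalation** Several ingredients below come from earlier work. Counting changes of the NOT gates along a chain is due to Markov [15]. Replacing NOT gates by constants and applying a monotone lower bound to the resulting circuits is the starting point of Amano and Maruoka [2] and of Rossman [19]. Jukna [13] uses disjoint copies of a hard function, with one output for each copy. Our contribution is the adaptive choice of a chain inside the zeros of the function, which lets the copies share one output.

Our converse iterates the pseudo-complement construction of Berkowitz [5] for slice functions. For formulas we use a decomposition of Guo and Komargodski [12], who obtained lower bounds against $n^{1/2-o(1)}$ negations from Rossman's theorem. Escalation into monotone models goes back to Raz and McKenzie [17] for depth and to Garg, Göös, Kamath and Sokolov [11] for size. Our theorem can be applied on top of either.

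**Outline of the Paper** Section 2 gives definitions, the monotone lower b\ounds that we use, and a lemma about fixing the values of NOT gates. Section 3 proves the escalation theorem, Theorems 1.1 and 1.2, and the converse. Section 4 proves the hierarchy theorem, and Section 5 treats depth and formula size. Section 6 lists open problems.

# 2 Preliminaries

Logarithms are to base 2. For $x,y\in\{0,1\}^n$, we write $|x|$ for the Hamming weight of $x$, and $x\le y$ if $x_i\le y_i$ for all $i$. We write $[P]$ for the truth value of a statement $P$.

## 2.1 Circuits, Negations and Composition

**Definition** A *circuit* is built from variables and the constants 0 and 1, using NOT gates and AND and OR gates of fan-in two. Its *size* is its number of gates. It is *monotone* if it has no NOT gates. We write $C(f)$ for the least size of a circuit computing $f$, and $C_t(f)$ for the least size of one with at most $t$ NOT gates.

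Thus $C_0$ is monotone complexity. Fixing variables to constants does not increase $C_t$, and adding unused variables does not change it.

We use two standard facts. First, the threshold function $[|x|\ge a]$ has monotone circuits of size $O(n^2)$. Second, by De Morgan's laws, if $C(f)\le s$ then some monotone circuit $G$ of size at most $2s$ satisfies
$$G(x_1,\dots,x_n,\neg x_1,\dots,\neg x_n)=f(x).$$

**Proposition 2.1** ([10, 3]). *The map $(z_1,\dots,z_q)\mapsto(\neg z_1,\dots,\neg z_q)$ is computed by a circuit of size $O(q\log(q+1))$ with $\lceil\log(q+1)\rceil$ NOT gates.*

**Definition** For $h:\{0,1\}^m\to\{0,1\}$ and $K\ge1$, the function $\mathrm{OR}_K\circ h$ on $Km$ variables is
$$(\mathrm{OR}_K\circ h)(y^1,\dots,y^K)=h(y^1)\vee\dots\vee h(y^K).$$
We call $y^i$ the $i$-th *block*. The function $\mathrm{AND}_K\circ h$ is defined in the same way.

## 2.2 Hard Functions for Monotone Circuits

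Let $\mathrm{CLIQUE}_{n,k}$ be the function of $\binom n2$ edge variables that tests for a clique on $k$ vertices. Let $\mathrm{MATCH}_n$ be the function of $n^2$ edge variables that tests a bipartite graph for a perfect matching. Where necessary, we extend a family of functions to all input lengths by adding unused variables.

**Proposition 2.2.**

*(i) ([9]) There is a family of monotone functions $h_m$ on $m$ variables, in P, with $C_0(h_m)\ge2^{m^{1/3-o(1)}}$. By [6], the same bound holds for a family in uniform $\mathsf{NC}^2$.*

*(ii) ([8]) There is a family of monotone functions $h_m$ on $m$ variables, in NP, with $C_0(h_m)\ge2^{m^{1/2-o(1)}}$.*

*(iii) ([1]) $C_0(\mathrm{CLIQUE}_{k^2,k})\ge2^{\Omega(\sqrt k)}$. For each fixed $k\ge3$, $C_0(\mathrm{CLIQUE}_{m,k})\ge m^{k-o(1)}$.*

*(iv) ([7]) $C_0(\mathrm{MATCH}_m)\ge2^{m^{1/3-o(1)}}$.*

## 2.3 Freezing the Negations

Let $\Gamma$ be a circuit with exactly $t$ NOT gates. Number them in a topological order, and let $u_j(x)$ be the value that enters the $j$-th NOT gate on input $x$.

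**Definition** The *state* of $\Gamma$ on $x$ is $u(x)=(u_1(x),\dots,u_t(x))$. The *potential* of $x$ is
$$\Phi(x)=\sum_{j=1}^t2^{t-j}u_j(x)\in\{0,\dots,2^t-1\}.$$

The next lemma says that, above any fixed input, a monotone circuit can either reproduce the output of $\Gamma$ or report that the potential has risen.

**Lemma 2.3.** *Let $\Gamma$ have size $s$ and depth $d$, and let $a$ be an input. There is a monotone circuit $W_a$, of size at most $s$ and depth at most $d+\lceil\log(t+1)\rceil$, such that every $x\ge a$ satisfies one of the following:*

*(A) $\Phi(x)=\Phi(a)$ and $W_a(x)=\Gamma(x)$;*

*(B) $\Phi(x)>\Phi(a)$ and $W_a(x)=1$.*

*Proof.* For each $j$, replace the $j$-th NOT gate by the constant $1-u_j(a)$. This gives a monotone circuit with $s-t$ gates. In this circuit, let $\tilde\Gamma$ be the function computed at the output, and let $\tilde u_j$ be the function computed at the node that fed the $j$-th NOT gate. Define
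$$W_a=\tilde\Gamma\ \vee\bigvee_{j:\,u_j(a)=0}\tilde u_j .$$
A balanced tree of at most $t$ OR gates gives the stated size and depth.

The node feeding the $j$-th NOT gate depends only on earlier NOT gates. Therefore, for every $x$,
$$u_i(x)=u_i(a)\text{ for all }i<j\quad\Longrightarrow\quad\tilde u_j(x)=u_j(x).\tag{1}$$
In the same way, $u(x)=u(a)$ implies $\tilde\Gamma(x)=\Gamma(x)$.

Let $x\ge a$. If $u(x)=u(a)$, then by (1) every term $\tilde u_j$ that occurs in $W_a$ is 0 at $x$, and (A) holds.

Otherwise let $j$ be the first index with $u_j(x)\ne u_j(a)$. By (1) and the monotonicity of $\tilde u_j$,
$$u_j(x)=\tilde u_j(x)\ge\tilde u_j(a)=u_j(a).$$
Hence $u_j(a)=0$ and $u_j(x)=\tilde u_j(x)=1$, so $W_a(x)=1$. The most significant bit in which $\Phi(x)$ and $\Phi(a)$ differ is 1 in $\Phi(x)$, so (B) holds. □

# 3 Hardness Escalation for Monotone Functions

**Overview of the Argument** Suppose that $\Gamma$ computes $\mathrm{OR}_K\circ h$ and is smaller than every monotone circuit for $h$. We start from the all-zero input and fill in the blocks one at a time, always with zeros of $h$. At the current input $a$, the circuit $W_a$, viewed as a function of the next block, accepts everything that $h$ accepts. It is too small to equal $h$, so it also accepts some zero of $h$. We put that zero in the block. The output of $\Gamma$ stays 0, so we are in case (B) and the potential rises. This can happen at most $2^t-1$ times.

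We first carry out this argument for the OR of disjoint blocks. We then show that Clique contains such an OR with a nearly quadratic number of blocks.

## 3.1 Escalation Based on Disjoint Blocks

**Theorem 3.1.** *Let $h$ be any monotone Boolean function and let $K\ge2^t$. Then*
$$C_t(\mathrm{OR}_K\circ h)\ge C_0(h)\qquad\text{and}\qquad C_t(\mathrm{AND}_K\circ h)\ge C_0(h).$$

*Proof.* We may assume that $h$ is not constant, so $h(0^m)=0$. Suppose that $\Gamma$ computes $\mathrm{OR}_K\circ h$, has at most $t$ NOT gates, and has size $s<C_0(h)$. We construct inputs $a^0\le a^1\le\dots\le a^K$ such that:

1. every block of $a^i$ is a zero of $h$;
2. blocks $i+1,\dots,K$ of $a^i$ equal $0^m$;
3. $\Phi(a^i)\ge i$.

Let $a^0$ be the all-zero input. Suppose that $a=a^{i-1}$ has been constructed. For $y\in\{0,1\}^m$, let $a\langle y\rangle$ be $a$ with its $i$-th block replaced by $y$. By property 2, $a\langle y\rangle\ge a$. By property 1, $\Gamma(a\langle y\rangle)=h(y)$.

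Put $M(y)=W_a(a\langle y\rangle)$. This function has a monotone circuit of size at most $s$, so $M\ne h$. In both cases of Lemma 2.3 we have $M(y)\ge h(y)$. Hence there is a $y$ with $M(y)=1$ and $h(y)=0$.

Set $a^i=a\langle y\rangle$. Properties 1 and 2 hold. Since $W_a(a^i)=1$ and $\Gamma(a^i)=0$, case (A) is impossible. Thus $\Phi(a^i)>\Phi(a^{i-1})$, which gives property 3.

We conclude that $K\le\Phi(a^K)\le2^t-1$, a contradiction.

For the second inequality, consider the dual $f^*(x)=\neg f(\neg x)$ of a function $f$. Exchanging AND with OR, and 0 with 1, turns a circuit for $f$ into a circuit for $f^*$ with the same NOT gates. So $C_t(f^*)=C_t(f)$ for all $t$. Since $h^*$ is monotone and $(\mathrm{AND}_K\circ h)^*=\mathrm{OR}_K\circ h^*$, the second inequality follows from the first. □

*Proof of Theorem 1.1.* Let $m=\lfloor n/2^t\rfloor$ and take $h_m$ from Proposition 2.2(i). Let $f_{n,t}$ be $\mathrm{OR}_{2^t}\circ h_m$, with unused variables added to make $n$ in all. It is monotone and computable in polynomial time. By Theorem 3.1, $C_t(f_{n,t})\ge2^{m^{1/3-o(1)}}$.

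If $t\le\log n-(3+\epsilon)\log\log n$, then $m\ge\lfloor\log^{3+\epsilon}n\rfloor$. The exponent is then at least $(\log n)^{1+\epsilon/3-o(1)}=\omega(\log n)$. □

The function $f_{n,t}$ has polynomial-size circuits with $\lceil\log(n+1)\rceil$ NOT gates, by De Morgan's laws and Proposition 2.1. So Theorem 1.1 is tight up to the term $O(\log\log n)$.

**Corollary 3.2.** *Let $w=n/2^t\to\infty$.*

- *The function in Theorem 1.1 can be taken in uniform $\mathsf{NC}^2$.*
- *There is a monotone function on $n$ variables, in NP, with $C_t\ge2^{w^{1/2-o(1)}}$. This is superpolynomial for $t\le\log n-(2+\epsilon)\log\log n$.*
- *$C_t(\mathrm{MATCH}_n)\ge2^{w^{1/3-o(1)}}$.*

*Proof.* For the first two statements, repeat the last proof with the other families in Proposition 2.2(i) and (ii).

For the third, let $m=\lfloor w\rfloor$ and choose $2^t$ vertex-disjoint copies of $K_{m,m}$ in $K_{n,n}$. Set the edges of a perfect matching on the remaining vertices to 1, and set all other edges outside the copies to 0. The restricted function is $\mathrm{AND}_{2^t}\circ\mathrm{MATCH}_m$. Apply Theorem 3.1 and Proposition 2.2(iv). □

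## 3.2 Escalation Based on Edge-Disjoint Cliques

Vertex-disjoint copies would give about $\log n$ negations for Clique, which is half of the scale. To reach the end of the scale we need nearly $n^2$ copies. These must share vertices, and we must ensure that edges from different copies never combine into a $k$-clique.

**Lemma 3.3.** *Let $m\ge2$ and $n\ge8m^2$. Put $d=\lceil4\log n/\log m\rceil$, and let $k\ge d^3$. There are $K\ge n^2/(8m^4)$ sets $B_1,\dots,B_K\subseteq\{1,\dots,n\}$, each of size $m$, such that:*

*(i) any two of the sets share at most one element;*

*(ii) in the union $U$ of the complete graphs on $B_1,\dots,B_K$, every $k$-clique lies inside a single $B_i$.*

*Proof.* By Bertrand's postulate there is a prime $p$ with $n/(2m)\le p\le n/m$. Note that $p\ge4m$. Identify $\{1,\dots,m\}\times\mathbb F_p$ with a subset of the vertices. A *line* is a set
$$\{(i,\alpha+\beta i):1\le i\le m\},\qquad\alpha,\beta\in\mathbb F_p .$$
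There are $p^2$ lines, and two distinct vertices lie on at most one common line.

Choose each line independently with probability $\rho=m^{-2}$, and let the $B_i$ be the chosen lines. Then (i) holds. We bound the probabilities of three bad events, using $m^d\ge n^4$.

*Too few lines are chosen.* The expected number of chosen lines is $\mu=p^2/m^2\ge n^2/(4m^4)\ge16$, and the variance is at most $\mu$. By Chebyshev's inequality, fewer than $\mu/2$ are chosen with probability at most $4/\mu\le1/4$.

*Some vertex $v$ has at least $d$ neighbors in $U$ on some line $\ell$, chosen or not, with $v\notin\ell$.* The lines joining $v$ to distinct points of $\ell$ are distinct. So this event has probability at most
$$n\,p^2\binom md\rho^d\le n^3m^{-d}\le1/n.$$

*Some $k$-clique of $U$ meets every line in fewer than $d$ points.* Fix a set $Q$ of $k$ vertices that meets every line in fewer than $d$ points. If $Q$ is a clique, then every pair in $Q$ lies on a chosen line. The number of distinct lines involved is at least
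$$\binom k2\Big/\binom d2\ \ge\ \frac{k(k-1)}{d^2}\ \ge\ \frac{kd}2 ,$$
where we used $k-1\ge d^3/2$. So this event has probability at most
$$n^k\rho^{kd/2}=n^km^{-kd}\le n^{-3k}\le1/n .$$

Since $n\ge32$, there is a choice of lines that avoids all three events. For this choice, $K\ge\mu/2\ge n^2/(8m^4)$.

Let $Q$ be a $k$-clique of $U$. It meets some line $\ell$ in at least $d$ points. A vertex of $Q$ outside $\ell$ would have at least $d$ neighbors on $\ell$, so $Q\subseteq\ell$. Any two vertices of $Q$ are adjacent, and $\ell$ is the only line through them. Hence $\ell$ was chosen, which proves (ii). □

**Theorem 3.4.** *Let $n,m,k$ be as in Lemma 3.3, and let $2^t\le n^2/(8m^4)$. Then*
$$C_t(\mathrm{CLIQUE}_{n,k})\ge C_0(\mathrm{CLIQUE}_{m,k}).$$

*Proof.* Set all edges outside $U$ to 0. By (i), the remaining variables split into $K$ disjoint blocks, one for each $B_i$. By (ii), the restricted function is $\mathrm{OR}_K\circ\mathrm{CLIQUE}_{m,k}$. Apply Theorem 3.1. □

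**Corollary 3.5.** *The following hold for all large $n$.*

*(i) If $\log^3n\le k\le n^{1/4}/2$ and $2^t\le n^2/(8k^8)$, then $C_t(\mathrm{CLIQUE}_{n,k})\ge2^{\Omega(\sqrt k)}$.*

*(ii) Fix $0<\epsilon<1/2$ and $k\ge(5/\epsilon)^3$. If $t\le(2-4\epsilon)\log n-4$, then $C_t(\mathrm{CLIQUE}_{n,k})\ge n^{\epsilon k-o(1)}$.*

*Proof.* For (i), take $m=k^2$. Then $n\ge8m^2$ and $d=\lceil2\log n/\log k\rceil\le\log n$, so $k\ge d^3$.

For (ii), take $m=\lceil n^\epsilon\rceil$. Then $d\le\lceil4/\epsilon\rceil\le5/\epsilon$. For large $n$ we also have $n\ge8m^2$ and $8m^4\le16n^{4\epsilon}$.

In both cases, apply Theorem 3.4 and Proposition 2.2(iii). □

*Proof of Theorem 1.2.* Let $n$ be large, and put
$$v=n^2/2^t,\qquad n'=\lfloor n/2\rfloor,\qquad k=\lfloor v^{1/8}/4\rfloor .$$
Since $\log^{25}n\le v\le n^2$, we have $\log^3n'\le k\le(n')^{1/4}/2$. Also
$$\frac{(n')^2}{8k^8}\ \ge\ \frac{4^8n^2}{72\,v}\ \ge\ 2^t .$$
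Corollary 3.5(i) gives $C_t(\mathrm{CLIQUE}_{n',k})\ge2^{\Omega(v^{1/16})}$.

It remains to obtain $\mathrm{CLIQUE}_{n',k}$ as a restriction of $\mathrm{CLIQUE}_{n,n'}$. Leave the edges among $n'$ vertices free. Join $n'-k$ further vertices to these and to each other, and make the remaining vertices isolated. The resulting graph has an $n'$-clique exactly when the free part has a $k$-clique.

The bound is superpolynomial because $v^{1/16}\ge(\log n)^{25/16}$. □

## 3.3 A Converse

We now show that $n/2^t$ also governs the upper bound. The idea is to cut the cube into $2^t$ bands according to Hamming weight, and to compute the function on each band by a monotone circuit.

**Definition** For a monotone function $f$ and an interval $I=\{a,\dots,b\}$ of weights, the *band function* $f_I$ is
$$f_I(x)=\begin{cases}0&\text{if }|x|<a,\\ f(x)&\text{if }a\le|x|\le b,\\ 1&\text{if }|x|>b.\end{cases}$$

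The function $f_I$ is monotone. If $I$ is split into consecutive intervals $I_1,\dots,I_R$ with largest elements $b_1<\dots<b_R$, then
$$f_I(x)=f_{I_R}(x)\ \vee\ \bigvee_{i<R}\Big(f_{I_i}(x)\wedge\neg[\,|x|>b_i\,]\Big).\tag{2}$$
Indeed, if $|x|\in I_i$, then the term for $I_i$ equals $f(x)$ and all other terms are 0. If $|x|<a$, all terms are 0. If $|x|>b$, then $f_{I_R}(x)=1$.

The case $|I|=1$ of the next lemma is Berkowitz's theorem [5].

**Lemma 3.6.** *Let $f$ be a monotone function of $n$ variables with $C(f)\le s$. Then*
$$C_0(f_I)=O\big((n+1)^{|I|}(s+n^2)\big).$$

*Proof.* Fix $a$. Let $T=O(s+n^2)$ be at least $2s$ and at least the monotone complexity of $[|x|\ge a]$. For each $b\ge a-1$ we build a monotone circuit $D_b$, of size at most $(n+1)^{b-a+1}T$, that

- accepts every $x$ with $f(x)=1$ and $|x|\ge a$, and
- rejects every $x$ with $f(x)=0$ and $|x|\le b$.

Let $D_{a-1}=[|x|\ge a]$. For $b\ge a$, take the monotone circuit $G$ of size at most $2s$ with $G(x,\neg x)=f(x)$. Write $x^{(i)}$ for $x$ with its $i$-th bit set to 0, and define
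$$D_b(x)=G\big(x,\ D_{b-1}(x^{(1)}),\dots,D_{b-1}(x^{(n)})\big).$$
Its size is at most $2s+n(n+1)^{b-a}T\le(n+1)^{b-a+1}T$.

Suppose that $f(x)=1$ and $|x|\ge a$. Whenever $x_i=0$ we have $x^{(i)}=x$, and so $D_{b-1}(x^{(i)})=1$. Thus $D_{b-1}(x^{(i)})\ge\neg x_i$ for all $i$, and $D_b(x)\ge G(x,\neg x)=1$.

Suppose that $f(x)=0$ and $|x|\le b$. Whenever $x_i=1$, the input $x^{(i)}$ has weight at most $b-1$, and it is a zero of $f$ by monotonicity. Thus $D_{b-1}(x^{(i)})\le\neg x_i$ for all $i$, and $D_b(x)\le G(x,\neg x)=0$.

Finally, $f_I=(D_b\wedge[|x|\ge a])\vee[|x|>b]$. □

**Theorem 3.7.** *For every monotone function $f$ of $n$ variables and every $t\ge0$,*
$$C_t(f)=O\Big((n+1)^{\lceil(n+1)/2^t\rceil+1}\,\big(C(f)+n^2\big)\Big).$$

*Proof.* Split $I=\{0,\dots,n\}$ into $R\le\min(2^t,n+1)$ intervals, each of length at most $\lceil(n+1)/2^t\rceil$. Compute $f=f_I$ by (2), using Lemma 3.6 for each band. Proposition 2.1 negates the $R-1$ thresholds with $\lceil\log R\rceil\le t$ NOT gates. □

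In particular, a superpolynomial lower bound against $\log n-O(1)$ negations, for any monotone function of $n$ variables in NP, would imply $\mathsf{NP}\not\subseteq\mathsf{P/poly}$.

# 4 Size Separations of the Negation Hierarchy

In this section we show that a bounded number of additional negations is useful almost everywhere on the scale. We first find a band function for which $r$ negations give a large saving over monotone circuits. Theorem 3.1 then shifts this gap from $0$ versus $r$ negations to $t$ versus $t+r$.

**Theorem 4.1.** *For every integer $r\ge1$ there are infinitely many $n$ with the following property. For every integer $0\le t\le\log n-9\log\log n$, some monotone function $f$ of $n$ variables satisfies*
$$C_{t+r}(f)=O(n^2)\qquad\text{and}\qquad C_t(f)\ge n^{2^{r/9}}.$$
*The implied constant is absolute.*

*Proof.* Let $\ell$ be a large multiple of $r$, let $m=2^\ell-1$, and take $h=h_m$ from Proposition 2.2(i). For $0\le j\le\ell$, split $\{0,\dots,m\}$ into consecutive intervals of length $2^j$. Let $S_j$ be the maximum of $C_0(h_I)$ over these intervals $I$, and put
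$$\lambda_j=\log\max\big(S_j,\ 2^{m^{1/8}}\big).$$
By Lemma 3.6, $S_0=m^{O(1)}$, so $\lambda_0=m^{1/8}$. Since $S_\ell=C_0(h)$, we have $\lambda_\ell\ge m^{1/4}$. Hence $\lambda_\ell/\lambda_0\ge m^{1/8}\ge2^{\ell/9}$.

The quotient $\lambda_\ell/\lambda_0$ is the product of the $\ell/r$ quotients $\lambda_{j+r}/\lambda_j$ with $j=0,r,\dots,\ell-r$. So one of these values of $j$ satisfies
$$\lambda_{j+r}\ge2^{r/9}\lambda_j .$$
In particular $\lambda_{j+r}>m^{1/8}$, and therefore $\lambda_{j+r}=\log S_{j+r}$.

Put $n=\lfloor2^{\lambda_j}\rfloor$, which tends to infinity with $\ell$. Then
$$S_j\le n,\qquad S_{j+r}\ge n^{2^{r/9}},\qquad m\le\lambda_j^8\le\log^9n .$$
Let $g=h_I$ be a band function with $|I|=2^{j+r}$ that attains $S_{j+r}$. Let $f=\mathrm{OR}_{2^t}\circ g$. This function has $2^tm\le n$ variables, and we add unused ones to make $n$. Theorem 3.1 gives
$$C_t(f)\ge C_0(g)\ge n^{2^{r/9}}.$$

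For the upper bound, split $I$ into $2^r$ intervals of length $2^j$, and apply (2) in each of the $2^t$ blocks. This uses $2^{t+r}\le2^t(m+1)\le2n$ band functions, each of monotone complexity at most $S_j\le n$. It also uses $2^t(2^r-1)\le2^{t+r}-1$ negated thresholds. Each threshold has a monotone circuit of size $O(m^2)=O(n)$. Proposition 2.1 negates all of them with $O(n\log n)$ gates, of which at most $t+r$ are NOT gates. The total size is $O(n^2)$. □

# 5 Depth and Formula Size

The proof of Theorem 3.1 needs two things: a potential with a small range, and a cheap monotone test that detects when the potential rises. Both are available for depth and for formula size.

**Definition** Let $\mathrm{Depth}_t(f)$ be the least depth of a circuit for $f$ with at most $t$ NOT gates. Let $L_t(f)$ be the least number of variable leaves in a formula for $f$ with at most $t$ NOT gates. The NOT gates may occur anywhere in the formula.

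For formulas the potential has range $O(t)$ in place of $2^t$. This follows from a decomposition of Guo and Komargodski [12]. We include a proof of the version that we need.

**Lemma 5.1.** *Let $F$ be a formula with $t\ge1$ NOT gates and $L$ variable leaves. There is a list of at most $5t$ monotone formulas, with at most $2L$ variable leaves in total, whose values on any input determine the value of $F$.*

*Proof.* Call a node *special* if it is a NOT gate, or if it is a binary gate with a NOT gate in each of its two subformulas. There are at most $2t-1$ special nodes.

For a special node $v$, walk from $v$ towards the root. Stop just below the next special node, or at the root if there is no such node, and call the stopping point $v'$. Every gate strictly above $v$ on this walk is an AND or OR gate whose other input is a monotone formula. Replacing the subformula at $v$ by 0, or by 1, therefore turns the subformula at $v'$ into a monotone formula. Put these two formulas in the list. Their values and the value at $v$ determine the value at $v'$.

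Also put in the list the input formula of each NOT gate that has no NOT gate below it. Every input of a special node is either one of these last formulas or a node $v'$. The root is also a node $v'$. By induction from the leaves, the listed values determine the value of $F$.

The list has at most $2(2t-1)+t\le5t$ members, and each variable leaf of $F$ occurs in at most two of them. □

**Theorem 5.2.** *Let $h$ be any monotone Boolean function.*

*(i) If $K\ge2^t$, then $\mathrm{Depth}_t(\mathrm{OR}_K\circ h)\ge\mathrm{Depth}_0(h)-\lceil\log(t+1)\rceil$.*

*(ii) If $K>5t$, then $L_t(\mathrm{OR}_K\circ h)\ge L_0(h)/2$.*

*Proof.* For (i), suppose that some circuit violates the bound. By Lemma 2.3, each circuit $M$ in the proof of Theorem 3.1 then has depth less than $\mathrm{Depth}_0(h)$. So $M\ne h$, and the rest of that proof is unchanged.

For (ii), we may assume that $h$ is not constant. Suppose that $F$ computes $\mathrm{OR}_K\circ h$ with at most $t$ NOT gates and fewer than $L_0(h)/2$ variable leaves. It has at least one NOT gate, since $h$ is a restriction of $\mathrm{OR}_K\circ h$. Take the list from Lemma 5.1. Let $\Psi(x)\le5t$ be the number of listed formulas that are true at $x$, and let $V_a$ be the OR of those that are false at $a$.

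Let $F(a)=0$ and $x\ge a$. Every listed formula that is true at $a$ is true at $x$. If $V_a(x)=0$, then all listed formulas have the same values at $x$ and at $a$, and so $F(x)=0$. If $V_a(x)=1$, then $\Psi(x)>\Psi(a)$.

Now construct $a^0,\dots,a^K$ as in Theorem 3.1, taking $M(y)=V_a(a\langle y\rangle)$. We have just seen that $M\ge h$. Also $M\ne h$, since $M$ has a monotone formula with fewer than $L_0(h)$ variable leaves. Choosing $y$ with $M(y)=1$ and $h(y)=0$ raises $\Psi$ at every step. Hence $K\le5t$, a contradiction. □

**Proposition 5.3** ([16]). *There is a family of monotone functions $h_m$ on $m$ variables, in NP, with $L_0(h_m)\ge2^{\Omega(m)}$ and hence $\mathrm{Depth}_0(h_m)=\Omega(m)$.*

**Corollary 5.4.** *Let $t=t(n)\ge1$ be computable in time polynomial in $n$.*

- *If $t\le\log n-\log\log n-\omega(1)$, there is a monotone function on $n$ variables in NP with $\mathrm{Depth}_t=\Omega(n/2^t)=\omega(\log n)$.*
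- *If $t=o(n/\log n)$, there is a monotone function on $n$ variables in NP with $L_t\ge2^{\Omega(n/t)}=n^{\omega(1)}$.*

*Proof.* Apply Theorem 5.2 to the function of Proposition 5.3 with $m=\lfloor n/K\rfloor$. Take $K=2^t$ in the first case and $K=5t+1$ in the second. □

# 6 Discussion

Theorem 3.1 turns every monotone size lower bound into an equal lower bound against $t$ negations, at the price of multiplying the number of variables by $2^t$. Any monotone lower bound of the form $2^{m^{\alpha-o(1)}}$ therefore gives superpolynomial bounds against $\log n-(1/\alpha+\epsilon)\log\log n$ negations. Several questions remain.

The first concerns the last $\log\log n$ negations. A function of $m$ variables has monotone complexity at most $2^{O(m)}$. So Theorem 3.1 cannot give superpolynomial bounds for $t\ge\log n-\log\log n$, whereas Theorem 3.7 shows equivalence with general circuits only at $t=\log n-O(1)$. Can the overhead $n^{O(w)}$ in Theorem 3.7 be reduced to $2^{O(w)}n^{O(1)}$? If so, $\log n-\log\log n$ negations would already give the full power of general circuits on monotone functions.

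The second concerns perfect matching. It has $n^2$ variables, but our bound reaches only about $\log n$ negations. We do not know an analogue of Lemma 3.3 for this problem. Does it have polynomial-size circuits with $(2-\epsilon)\log n$ negations?

Finally, the functions in Theorem 4.1 are found by a pigeonhole argument, and only for infinitely many input lengths. It would be useful to have a natural family that exhibits the same hierarchy at every length.
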